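# The Douady space of a compact Kähler space is Kähler

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Douady space of a compact Kähler space, and more generally every Quot space over it, is a Kähler space. Neither the ambient space nor the parameter space is assumed smooth or reduced. This answers a question of Hironaka. For a non-compact Kähler space, the conclusion holds near every compact analytic subset of the Douady space but can fail globally.

## 1. Introduction

For a coherent sheaf $E$ on a complex space $X$, Douady [Do] constructed the complex space $\operatorname{Quot}(E)$ of coherent quotients of $E$ with compact support. The Douady space $D(X)=\operatorname{Quot}(\mathcal O_X)$ parametrizes the compact subspaces of $X$. If $X$ is projective, the connected components of these spaces are projective, by Grothendieck. Hironaka asked whether $D(X)$ is Kähler when $X$ is Kähler (see the introduction of [V]). The question is recorded as open for compact $X$ in [Ab, §4].

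The best previous results, for $X$ compact Kähler, are the following.

* Fujiki [F1, F2] proved that the irreducible components of $\operatorname{Quot}(E)_{\rm red}$ are compact and of class $\mathcal C$. They are therefore *bimeromorphic* to Kähler manifolds. Toma [T1, T2] proved that the connected components are compact.
* Varouchas [V] and Barlet–Varouchas [BV] proved that the *cycle space* is Kähler.
* Axelsson and Schumacher [AS] studied the Weil–Petersson current on components of $D(X)$ whose general member is smooth. It is positive, has continuous potentials, and is a Kähler form on the locus of submanifolds. It depends only on the underlying cycles, so it vanishes along families with constant cycle.
* Lübke and Teleman [LT] constructed Kähler metrics on the smooth part of certain Quot spaces.

**Theorem A.** *Let $X$ be a compact Kähler space and $E$ a coherent sheaf on $X$. Then $\operatorname{Quot}(E)$, with its possibly non-reduced structure, is a Kähler space. In particular $D(X)$ is Kähler.*

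*If $(X,\omega)$ is a compact Kähler manifold, $Q$ is a connected component of $\operatorname{Quot}(E)$, and $F$ is the universal quotient on $X\times Q$, then*
$$\lambda(t)=\Big[\int_X \operatorname{ch}(F)\operatorname{td}(X)\,e^{t\omega}\Big]_{\deg 2}\in H^2(Q,\mathbb R)$$
*is a Kähler class for all real $t\gg0$.*

When $\omega$ represents an ample line bundle, $\lambda(t)$ is Grothendieck's polarization $c_1(\det Rp_*F(t))$.

**Theorem B.** *Let $X$ be any Kähler space and $E$ a coherent sheaf on $X$. Every compact analytic subset of $\operatorname{Quot}(E)$ has a Kähler open neighbourhood.*

**Theorem C.** *There is a non-compact Kähler fourfold whose Douady space of subspaces of length two is not Kähler.*

The proof of Theorems A and B has two parts. In §§3–5 we construct $\lambda(t)$ and show that it has local potentials on an arbitrary parameter space. For singular $X$ this requires a substitute for an ambient manifold. In §6 we prove positivity. The Weil–Petersson current detects the motion of supports, and the next coefficient of $\lambda(t)$ detects the motion of a pure sheaf on a fixed support. The filtration by dimension combines these two facts. A gluing argument in §7 finishes the proof.

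## 2. Conventions and quoted results

We use the definitions of [V]. If $Q$ is defined in a domain by an ideal $\mathcal I$, smooth functions on $Q$ are smooth functions on the domain modulo $\mathcal I+\overline{\mathcal I}$. Taking imaginary parts gives an exact sequence
$$0\to\mathbb R\to\mathcal O_Q\to PH_Q\to0 .$$

A *form with potentials* $\theta$ is a system of smooth real functions $\theta_i$ on an open cover, with $\theta_i-\theta_j\in PH_Q$. It has a class $\{\theta\}\in H^2(Q,\mathbb R)$, normalized so that on a manifold it is the class of $dd^c\theta_i=\frac{i}{2\pi}\partial\bar\partial\theta_i$. Smooth functions form a fine sheaf, so:

**(2.1)** *A class in $H^2(Q,\mathbb R)$ is the class of a form with potentials if and only if its image in $H^2(Q,\mathcal O_Q)$ is zero.*

The form $\theta$ is *Kähler at $x$* if the Levi form of $\theta_i$ is positive definite on the Zariski tangent space $T_xQ$. This is an open condition on $x$. The space $Q$ is Kähler if it has a form that is Kähler at every point.

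A *family* over $S$ is a coherent sheaf on $X\times S$, flat over $S$, with support proper over $S$. Projections to the parameter space are denoted by $p$. Obvious pullbacks are often omitted.

We use resolution of singularities, Hironaka's flattening theorem [Hi], and the following results.

* **(K1)** Every compact irreducible reduced subspace of $\operatorname{Quot}(E)$ is of class $\mathcal C$ when $X$ is Kähler [F2]. (For non-compact $X$, the family lives on a compact subspace of $X$, to which [F2] applies.) Class $\mathcal C$ is stable under images. Each irreducible space in it has a *Kähler model*, that is, a modification which is a compact Kähler manifold [V].
* **(K2)** If $X$ is compact Kähler, the connected components of $\operatorname{Quot}(E)$ are compact. More generally, for a proper Kähler morphism, the connected components of the relative Quot space are proper over the base [T2].
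* **(K3)** On a compact Kähler manifold, a big class contains a Kähler current that is smooth outside a proper analytic subset [De]. For every proper analytic subset there is a quasi-plurisubharmonic function with logarithmic poles along it that is smooth elsewhere [DP, Lemma 2.1].
* **(K4)** On a connected compact Kähler manifold, a closed positive $(1,1)$-current that is smooth and strictly positive near some point has big class. This is a special case of Boucksom's theorem that a class of positive volume is big [Bo].

## 3. Chern characters with supports

Let $\mathcal M$ be a finite-dimensional complex space. Let $G$ be a coherent sheaf on $\mathcal M$ which is *perfect* (it locally has finite free resolutions), with support in a closed set $Z$. Its topological Chern character with supports has components $\operatorname{ch}_k(G)\in H^{2k}_Z(\mathcal M,\mathbb R)$. We use its standard properties [AH, Iv].

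* **(C1)** It is additive and commutes with derived pullback. For a vector bundle $V$ on $\mathcal M$, one has $\operatorname{ch}(V\otimes G)=\operatorname{ch}(V)\operatorname{ch}(G)$.
* **(C2)** If $\mathcal M$ is a manifold and $Z$ is analytic of codimension at least $c$, then $\operatorname{ch}_k(G)=0$ for $k<c$, and $\operatorname{ch}_c(G)$ is dual to the codimension $c$ cycle of $G$.

Let $\Omega^{<k}_{\mathcal M}$ denote the complex $\mathcal O\to\Omega^1\to\dots\to\Omega^{k-1}$.

**Lemma 3.1.** *The image of $\operatorname{ch}_k(G)$ in $\mathbb H_Z^{2k}(\mathcal M,\Omega^{<k}_{\mathcal M})$ is zero.*

*Proof.* This follows from Gillet's construction of Chern classes [Gi]. We recall it to show that smoothness plays no role. We may assume $k>0$.

Let $\mathbf K$ be the presheaf assigning to an open set the $K$-theory space of its perfect complexes. Its stalk at $x$ is $\mathbb Z\times BGL(\mathcal O_x)^+$. So $\mathbb Z\times BGL(\mathcal O)\to\mathbf K$ is a homology isomorphism on stalks, and it induces isomorphisms on cohomology with coefficients in any bounded complex of sheaves.

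The universal class $\operatorname{ch}_k$ on the simplicial manifolds $B_\bullet GL_r$ lifts, compatibly in $r$, to cohomology with coefficients in the real Deligne complex
$$\mathcal D(k)=\operatorname{Cone}(\mathbb R\to\Omega^{<k})[-1]$$
(see [Be]; we omit the Tate twist). Holomorphic forms pull back to arbitrary complex spaces. We thus obtain a reduced class in $\mathbb H^{2k}(\mathbf K,\mathcal D(k))$.

The sheaf $G$ defines a section of $\mathbf K$ trivialized outside $Z$, and hence a class in $\mathbb H^{2k}_Z(\mathcal M,\mathcal D(k))$. Its image in real cohomology is the topological class $\operatorname{ch}_k(G)$, by naturality for the map from $\mathcal O$ to the sheaf of continuous functions. The long exact sequence of the cone gives the assertion. ∎

## 4. A substitute for an ambient manifold

The space $T$ below is locally a union of coordinate subspaces of some $\mathbb C^b$. If $P$ is a manifold, a *smooth form* on an open subset of $P\times T$ means a collection of smooth forms on the corresponding smooth pieces, compatible under restriction. These forms give a fine resolution of $\mathbb C$, since radial contraction proves the Poincaré lemma. A closed current supported in a closed set $K$ therefore has a class in the Borel–Moore homology $H^{BM}_*(K,\mathbb C)$.

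**Proposition 4.1.** *Let $(X,\omega)$ be a Kähler space and $X_0\subset X$ a compact set. After replacing $X$ by a neighbourhood of $X_0$, there exist:*

* *a compact space $T$ as above, and an open set $Y\subset X\times T$ with projection $q:Y\to X$;*
* *a compact Kähler manifold $(P,h)$ of dimension $\ell$, an open set $M\subset P\times T$, and a closed embedding $Y\subset M$ over $T$;*
* *a closed current $\Theta$ of dimension $2\ell$ on $M$, supported in a closed set $K$ such that $K\cap Y$ is proper over $X$.*

*They have the following properties.*

1. *$\Theta$ vanishes on forms of holomorphic degree greater than $\ell$.*
2. *The class $[\Theta]\in H_{2\ell}^{BM}(K,\mathbb C)$ is real.*
3. *On $Y$ one has $\{h\}=q^*\{\omega\}+\beta$, where $\beta\in H^2(T,\mathbb R)$ and $\beta\cap[\Theta]=0$.*
4. *For each $x\in X$ there are a neighbourhood $V$ of $x$ and a point $\zeta\in T$, with $V\times\{\zeta\}\subset Y$, such that $\Theta$ is homologous to a current equal to $[P\times\{\zeta\}]$ near $q^{-1}(V)$. Here $K$ may be enlarged, keeping $K\cap Y$ proper over $X$.*

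If $X$ is a compact manifold, we always take $T$ to be a point, $Y=M=P=X$, $h=\omega$ and $\Theta=[X]$. A reader interested only in that case can skip the proof. The general construction is in the spirit of Levy's almost complex embeddings [Le], and uses the logarithmic currents familiar from regulator maps [Go].

*Proof.* **Covers.** After shrinking $X$, we can choose finite open covers $V_i\subset U_i$ with the following properties.

* There are locally closed embeddings $z_i:U_i\to\mathbb C^{e}$.
* If $V_i\cap V_j\neq\emptyset$, then $\overline V_i\subset U_j$.
* The form $\omega$ has potentials $\varphi_i$ on $U_i$ with $\varphi_i-\varphi_j=\log|g_{ij}|^2$, where $g_{ij}\in\mathcal O^*(U_i\cap U_j)$, $g_{ii}=1$ and $g_{ji}=g_{ij}^{-1}$.
* Each $\gamma_{ijk}=g_{ij}g_{jk}g_{ki}$ is a constant of modulus one.

Indeed, the $g_{ij}$ exist on a fine enough cover, and the $\gamma_{ijk}$ are then locally constant. Shrink that cover slightly. Then take for $V_i,U_i$ concentric metric balls of radii $\delta,4\delta$, with $\delta$ small.

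Let $\mathcal N$ be the nerve of $(V_i)$. For $I\in\mathcal N$ put $V_I=\bigcap_{i\in I}V_i$.

**The space $T$.** Consider the reduced spaces
$$T(i)=\big\{(\zeta_{ij})_j:\ \zeta_{ii}=1,\ \{j:\zeta_{ij}\ne0\}\in\mathcal N\big\}.$$
Glue $\{\zeta_{ij}\neq0\}\subset T(i)$ to $\{\zeta_{ji}\ne0\}\subset T(j)$ by
$$\zeta_{ij}\zeta_{jk}=\gamma_{ijk}^{-1}\zeta_{ik}.$$
Both sides are zero if $\{i,j,k\}\notin\mathcal N$. The cocycle identity for $\gamma$ makes the gluing consistent.

The resulting space $T$ is the union of the closed subspaces $T_I$, $I\in\mathcal N$, on which the coordinates indexed outside $I$ vanish. If $|I|=r+1$, then $T_I\cong\mathbb P^r$. Its homogeneous coordinates are well defined up to constant factors of modulus one.

The functions $\psi_i=\log\sum_j|\zeta_{ij}|^2$ satisfy $\psi_i-\psi_j=\log|\zeta_{ij}|^2$. Let $\beta$ be the class of this form with potentials.

**The embedding.** Put
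$$Y=(X\times T)\setminus\bigcup_j\Big((X\setminus U_j)\times\bigcup_{I\ni j}T_I\Big).$$
This set is open. It contains $Y_0=\bigcup_I\overline V_I\times T_I$, by the second property of the covers.

On $Y\cap(X\times T(i))$, the functions $u_{ij}=\zeta_{ij}g_{ij}$ and $u_{ij}z_j$, extended by zero, are holomorphic. Indeed, near each point either $x\in U_j$ or $\zeta_{ij}$ vanishes identically. We have $u_{ij}u_{jk}=u_{ik}$. Hence
$$(x,\zeta)\longmapsto\big([\,u_{ij}:u_{ij}z_j\,]_j,\ \zeta\big)$$
is a well-defined map $Y\to\mathbb P^\ell\times T$. Over $T(i)$ its affine coordinates include $z_i$, so it is a locally closed embedding.

Let $P=\mathbb P^\ell$, let $h$ be the Fubini–Study form, and let $M$ be an open set in which $Y$ is closed. The equality $\log|u_{ij}|^2=\log|g_{ij}|^2+\log|\zeta_{ij}|^2$ gives $\{h\}=q^*\{\omega\}+\beta$ on $Y$.

**The current.** On $\mathbb P^r$ define a current of dimension $r$ by
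$$C_r(\phi)=\pm(2\pi i)^{-r}\int_{\mathbb P^r} d\log\frac{t_1}{t_0}\wedge\dots\wedge d\log\frac{t_r}{t_0}\wedge\phi .$$
We choose the signs so that $C_0$ is a point and the residue formula reads
$$C_r(d\phi)=\sum_a(-1)^aC_{r-1}(\phi|_{t_a=0}).\tag{4.1}$$
The current $C_r$ is invariant under the torus and alternating under permutations of the coordinates. It therefore defines a current $C_I$ on $T_I$ for each oriented simplex $I$.

Using a metric on $M$, set
$$O_i=\{y:\operatorname{dist}(y,q^{-1}V_i)<\operatorname{dist}(y,Y\setminus q^{-1}V_i)\}.$$
Then $O_i\cap Y=q^{-1}V_i$, and $(O_i)$ has nerve $\mathcal N$. Replace $M$ by $\bigcup O_i$, and take a smooth partition of unity $(\rho_i)$ subordinate to $(O_i)$. The Whitney forms
$$w_{i_0\dots i_r}=r!\sum_a(-1)^a\rho_{i_a}\,d\rho_{i_0}\wedge\dots\wedge\widehat{d\rho_{i_a}}\wedge\dots\wedge d\rho_{i_r}$$
satisfy $dw_I=\sum_jw_{jI}$. By this identity and (4.1), the current
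$$\Theta(\phi)=\sum_{I\in\mathcal N}(-1)^{|I|-1}\big([P]\times C_I\big)(w_I\wedge\phi)$$
is closed. It is supported in
$$K=\bigcup_I\Big((P\times T_I)\cap\bigcap_{i\in I}\operatorname{supp}\rho_i\Big).$$
The set $K\cap Y$ is closed in $Y_0$, so it is proper over $X$.

**The four properties.** The logarithmic form defining $C_I$ has top holomorphic degree on $T_I$. This gives (1). It also gives $dd^c\psi_i\wedge\Theta=0$, which completes (3).

For (2), we construct currents $B_r$ of dimension $r+1$ on $\mathbb P^r$, alternating and invariant under the compact torus, with $B_0=0$ and
$$B_r(d\phi)=(C_r-\overline C_r)(\phi)-\sum_a(-1)^aB_{r-1}(\phi|_{t_a=0}).$$
By induction, the right side is a closed, invariant, alternating current. Permutations act trivially on $H_*(\mathbb P^r)$, so for $r\geq1$ this current is exact. Averaging a primitive gives $B_r$. It follows that
$$(\Theta-\overline\Theta)(\phi)=\sum_I([P]\times B_I)(w_I\wedge d\phi),$$
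which proves (2).

Finally, two partitions of unity give homologous currents: apply the construction to their linear interpolation on $M\times[0,1]$. If $x\in V\Subset V_i$, choose a partition with $\rho_i=1$ near $q^{-1}(\overline V)$. This proves (4), with $\zeta$ the point $T_{\{i\}}$. ∎

## 5. The classes $\lambda_j$

Fix data as in Proposition 4.1. Let $F$ be a family over a finite-dimensional complex space $S$, with support $Z$. Let $F_Y$ be its pullback to $Y\times S$, regarded as a sheaf on $M\times S$, and let $Z_Y$ be its support. The sheaf $F_Y$ is flat over $T\times S$, and $M\times S\to T\times S$ is smooth. Hence $F_Y$ is perfect.

Let $\pi:K\times S\to S$ be the projection. Since $Z_Y\cap(K\times S)$ is proper over $S$, there is a slant product
$$H^a_{Z_Y}(M\times S,\mathbb R)\to\mathbb H^a(S,R\pi_!\mathbb R)\to H^{a-2\ell}(S,\mathbb R),\qquad c\mapsto c/[\Theta].$$
Define classes $\lambda_j(F)\in H^2(S,\mathbb R)$ by
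$$\lambda_F(t)=\sum_j\lambda_j(F)\,t^j=\big[\operatorname{ch}(F_Y)\operatorname{td}(P)\,e^{th}\big]_{\deg 2\ell+2}\big/[\Theta].$$
By (C1) and flatness, they are additive in $F$ and commute with base change. For a compact manifold $X$, this is the class in Theorem A.

**Proposition 5.1.** *Each $\lambda_j(F)$ is the class of a form with potentials on $S$.*

*Proof.* The class $\lambda_j(F)$ is a sum of terms $(\operatorname{ch}_k(F_Y)\cup\{\eta\})/[\Theta]$, where $\eta$ is a closed form on $P$ of type $(\ell+1-k,\ell+1-k)$. By (2.1), it suffices to show that each term vanishes in $H^2(S,\mathcal O_S)$.

Let $\mathcal A^\bullet$ be the complex of sheaves on $M\times S$ of smooth forms on $M$ with values in $\mathcal O_S$. Let $\mathsf F^k\subset\mathcal A^\bullet$ consist of the forms of holomorphic degree at least $k$. By Proposition 4.1(1), the assignment $\phi\mapsto\Theta(\eta\wedge\phi)$ is a map of complexes
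$$\pi_!\big((\mathcal A^\bullet/\mathsf F^k)|_{K\times S}\big)\to\mathcal O_S[2-2k].$$
The terms of $\mathcal A^\bullet/\mathsf F^k$ are modules over the smooth functions on $M$, so they are $\pi_!$-acyclic. We obtain maps
$$H^{2k}_{Z_Y}(M\times S,\mathbb C)\to\mathbb H^{2k}_{Z_Y}(M\times S,\mathcal A^\bullet/\mathsf F^k)\to H^2(S,\mathcal O_S).$$

The composite sends $c$ to the image of $(c\cup\{\eta\})/[\Theta]$. To see this, compute the slant product with the subcomplex of forms that are locally constant in $S$, which is a $\pi_!$-acyclic resolution of $\mathbb C$.

The map $\mathbb C\to\mathcal A^\bullet/\mathsf F^k$ factors through $\Omega_{M\times S}^{<k}$. By Lemma 3.1, the first arrow therefore kills $\operatorname{ch}_k(F_Y)$. ∎

Now let $S$ be a manifold of dimension $m$. Let $G$ be any coherent sheaf on an open set $U\subset X\times S$, with support in a closed analytic set $Z\subset U$. Remove from $M\times S$ the closed set of points of $Y\times S$ not lying over $U$. On the remaining open set, which is smooth over $T$, the sheaf $G_Y$ is $T$-flat and hence perfect. Define
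$$\tau(G)=q_*\big(\operatorname{ch}(G_Y)\operatorname{td}(P)\cap([\Theta]\times[S])\big),$$
with components $\tau_r(G)\in H^{BM}_{2r}(Z,\mathbb R)$.

**Lemma 5.2.**

1. *$\tau$ is additive, and it is compatible with restriction to open sets and with enlarging $Z$.*
2. *If $\dim Z\le r$, then $\tau_r(G)$ is the class of the $r$-dimensional cycle of $G$.*
3. *If $Z$ is a manifold and $V$ is a vector bundle on $Z$, then $\tau(V)=\operatorname{ch}(V)\cap\tau(\mathcal O_Z)$.*
4. *For a family $F$, the class $j!\,\lambda_j(F)$ is Poincaré dual to $p_*(\{\omega\}^j\cap\tau_{m+j-1}(F))$.*

*Proof.* (1) follows from (C1).

Assertion (2) can be checked locally on $Z$. There, Proposition 4.1(4) reduces it to (C2) on the manifold $P\times\{\zeta\}\times S$.

For (3), the embedding of $Z_Y$ is an embedding of spaces smooth over $T$. Locally it has the form $Z_Y\times\{0\}\subset Z_Y\times\mathbb C^c$. Deform it to the zero section of its normal bundle. The Thom isomorphism identifies cohomology with supports along the deformation, and (C1) identifies the Chern characters. The pullback of $V$ extends to the normal bundle, so there (C1) gives $\operatorname{ch}(V_Y)=\operatorname{ch}(V)\operatorname{ch}(\mathcal O_{Z_Y})$. The projection formula gives (3).

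For (4), Proposition 4.1(3) allows us to replace $e^{th}$ by $e^{t\omega}$ after capping with $[\Theta]\times[S]$. Then apply the projection formula. ∎

## 6. Positivity

In this section $A$, $B$ and $S$ are connected compact Kähler manifolds. For real $(1,1)$-classes, $a\le b$ means that $b-a$ is pseudoeffective. "Generically injective" means injective on a dense Zariski open set.

Let $f:A\to B$ be surjective, and let $a$ be a real $(1,1)$-class on $A$. We call $a$

* *$f$-bounded* if $-f^*\kappa\le a\le f^*\kappa$ for some Kähler class $\kappa$ on $B$;
* *$f$-big* if $a+f^*\kappa$ is big for some Kähler class $\kappa$ on $B$.

The $f$-bounded classes form a vector space containing all pullbacks from $B$.

**Lemma 6.1.** *Let $R$ and $R'$ be closed positive $(1,1)$-currents on $A$ and $B$. If $R\le f^*R'$ over a dense Zariski open set $B^\circ$, then $\{R\}$ is $f$-bounded.*

*Proof.* By the Skoda–El Mir and support theorems, $R=\mathbf 1_{f^{-1}B^\circ}R+[\Delta]$, where $\Delta$ is an effective real divisor lying over $B\setminus B^\circ$. By (K3), there is a closed positive current $R''$ on $B$ with logarithmic poles along $B\setminus B^\circ$. Siu's theorem gives $[\Delta]\le Cf^*R''$ for large $C$. Thus $0\le R\le f^*(R'+CR'')$. ∎

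### 6.1. Motion of the support

A *family of $d$-folds* over $B$ is a subspace of $X\times B$, proper and flat over $B$, whose general fibre is reduced of pure dimension $d$. The next lemma is the generic positivity of the Weil–Petersson current, as in [AS, §3].

**Lemma 6.2.** *Let $f:B\to A$ be surjective. Let $Z_\alpha$ be finitely many families of $d$-folds over $B$ such that $b\mapsto(f(b),(Z_{\alpha,b})_\alpha)$ is generically injective. Then, for all $m_\alpha>0$ and every Kähler class $\kappa$ on $A$, the class*
$$\sum_\alpha m_\alpha\lambda_{d+1}(\mathcal O_{Z_\alpha})+f^*\kappa$$
*is big.*

*Proof.* By Lemma 5.2, $(d+1)!\,\lambda_{d+1}(\mathcal O_{Z_\alpha})$ is the class of the positive current $p_*([Z_\alpha]\wedge\omega^{d+1})$. Computing on a resolution of $Z_\alpha$ shows that this current is smooth on a dense Zariski open set.

Let $b$ be general, and suppose that $v\ne0$ is a null vector at $b$ of the resulting representative of our class. Then $df(v)=0$. At a general point of $Z_{\alpha,b}$, the form $\omega$ is degenerate on the $(d+1)$-dimensional space $dp^{-1}(\mathbb Cv)\subset TZ_\alpha$. Since $\omega$ is positive definite on the tangent spaces of $X$, the vector $(0,v)$ is tangent to $Z_\alpha$ there.

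Thus the Kodaira–Spencer image of $v$ in $\operatorname{Hom}(\mathcal I_{Z_{\alpha,b}},\mathcal O_{Z_{\alpha,b}})$ vanishes generically. It is zero because $Z_{\alpha,b}$ is reduced. This is impossible, since a generically injective map is an immersion at a general point. Now apply (K4). ∎

### 6.2. Motion of a pure sheaf on its support

This is the main positivity statement.

**Proposition 6.3.** *Let $f:A\to B$ be surjective, and let $E'$ be a coherent sheaf on $X\times B$. Let $Z_\alpha$ be finitely many distinct families of $d$-folds over $B$, with each $Z_\alpha\times_BA$ irreducible. Let $G$ be a family over $A$ that is a quotient of the pullback of $E'$. Assume that:*

* *the support of $G$ is $\bigcup_\alpha Z_\alpha\times_BA$;*
* *the general fibre $G_a$ has no nonzero subsheaf of dimension less than $d$;*
* *the map $a\mapsto(f(a),\,E'_{f(a)}\twoheadrightarrow G_a)$ is generically injective.*

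*Then $\lambda_d(G)$ is $f$-big.*

*Proof.* If $G=0$, then $f$ is bimeromorphic and the claim is clear. Assume $G\neq0$.

**Step 0: notation.** Let $m=\dim A$. Let $Z_B$ be the reduced union of the $Z_\alpha$, and let $Z=Z_B\times_BA$, with ideal $\mathcal I$ in $X\times A$. Choose $k$ with $\mathcal I^kG=0$, and put
$$G_i=\mathcal I^iG/\mathcal I^{i+1}G\qquad(0\le i<k).$$

Let $\mathfrak m$ be the ideal in $Z\times X$ of the graph of $Z\to X$. Let $\varrho:Z\times X\to X\times A$ be the map $((x,a),x')\mapsto(x',a)$. The sheaf of jets
$$J=\varrho^*G/\mathfrak m^k\varrho^*G$$
is a coherent $\mathcal O_Z$-module through the first projection. Its fibre at $(x,a)$ is $G_a/\mathfrak m_x^kG_a$.

The same constructions applied to $E'$ give coherent sheaves on $Z_B$ whose pullbacks surject onto $G_i$ and $J$.

Choose a dense Zariski open set $B^\circ$ over which $f$ is a submersion. Choose a dense Zariski open set $Z_B^\circ\subset Z_B$, lying over $B^\circ$ and smooth over it, on which the $Z_\alpha$ are reduced and disjoint. Its preimage $Z^\circ\subset Z$ is a manifold of dimension $m+d$, with one connected component for each $\alpha$.

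Choose Kähler resolutions $W_B\to Z_B$ and $\nu:W\to Z_{\rm red}$, with a compatible holomorphic map $\mu:W\to W_B$. Choose them so that all the sheaves just introduced, and $\operatorname{Sym}^e\Omega_{Z_B/B}$ for $e<k$, pull back to sheaves that are locally free modulo torsion. Let $Z'\subset Z^\circ$ be the open set over which $\nu$ is an isomorphism. Its complement in $Z^\circ$ has codimension at least two.

For a coherent $\mathcal O_Z$-module $H$, put $c(H)=c_1(\det\nu^*H)$. This is $c_1(\nu^*H/\text{torsion})$ plus the class of the effective divisor of the torsion. Define
$$\Pi:H^{1,1}(W,\mathbb R)\to H^{1,1}(A,\mathbb R),\qquad \Pi(\xi)=p_*(\{\omega\}^d\cdot \xi).$$
This map preserves pseudoeffectivity.

Call a class on $W$ *negligible* if it lies in the span of $\mu^*H^{1,1}(W_B,\mathbb R)$ and the classes of prime divisors disjoint from $\nu^{-1}Z'$. Write $\xi\preceq\xi'$ if $\xi'-\xi$ is pseudoeffective modulo negligible classes. The class $c(H)$ is additive in $H$ modulo negligible classes, because $\nu^*$ is exact over $Z'$.

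**Step 1: $\Pi$ sends negligible classes to $f$-bounded classes.** First let $\Gamma\subset Z\setminus Z'$ be irreducible of dimension $m+d-1$. Then $\Gamma$ lies over $Z_B\setminus Z_B^\circ$. Let $\Gamma_B$ be the union of the components of this last set that have dimension $\dim B+d-1$. Over $B^\circ$ we have
$$p_*([\Gamma]\wedge\omega^d)\le f^*p_*([\Gamma_B]\wedge\omega^d).$$
By Lemma 6.1,
$$p_*(\{\omega\}^d\cap[\Gamma])\ \text{ is $f$-bounded.}\tag{6.1}$$

A prime divisor of $W$ disjoint from $\nu^{-1}Z'$ either maps onto such a $\Gamma$, or is contracted by $\nu$ and has zero image under $\Pi$.

If $\kappa$ is a Kähler form on $W_B$, then $p_*(\omega^d\wedge\mu^*\kappa)=f^*p_*(\omega^d\wedge\kappa)$ over $B^\circ$, so Lemma 6.1 applies again. Kähler classes span $H^{1,1}(W_B,\mathbb R)$, which completes the step.

**Step 2: the class $d!\,\lambda_d(G)-\Pi\big(\sum_ic(G_i)\big)$ is $f$-bounded.** Let $r_\alpha$ be the sum of the ranks of the $G_i$ on the component of $Z^\circ$ indexed by $\alpha$. Consider the class
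$$\tau_{m+d-1}(G)-\sum_\alpha r_\alpha\,\tau_{m+d-1}(\mathcal O_{Z_\alpha\times_BA})-\nu_*\Big(\sum_ic(G_i)\cap[W]\Big)$$
in $H_{2(m+d-1)}(Z,\mathbb R)$.

On $Z'$, each $G_i$ is an extension of a vector bundle by a torsion sheaf. Lemma 5.2(1)–(3) shows that the class restricts to zero on $Z'$. It therefore comes from $Z\setminus Z'$, and is a linear combination of classes $[\Gamma]$ as in (6.1).

The claim follows from Lemma 5.2(4), from (6.1), and from $\lambda_d(\mathcal O_{Z_\alpha\times_BA})=f^*\lambda_d(\mathcal O_{Z_\alpha})$.

**Step 3: maps to Grassmann bundles.** Let $H$ be $J$ or one of the $G_i$. The vector bundle $\nu^*H/\text{torsion}$ is a quotient of $\mu^*V$, where $V$ is the vector bundle on $W_B$ obtained in the same way from $E'$. This defines a map $g_H$ from $W$ to a Grassmann bundle of $V$, with the appropriate rank on each component.

The Grassmann bundle has a Kähler form $\kappa_H$ whose class is the determinant of the universal quotient plus a class from $W_B$. Hence
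$$0\le g_H^*\{\kappa_H\}\preceq c(H).\tag{6.2}$$

**Step 4: the determinant of $J$.** Filter $J$ by the images of $\mathcal I^i\varrho^*G$. The pullback of $\mathcal I$ is contained in $\mathfrak m$, so the $i$-th graded piece is a quotient of $\varrho^*G_i/\mathfrak m^{k-i}\varrho^*G_i$. This is a module on $Z\times_AZ$, where $\mathfrak m$ is the ideal of the diagonal. Refining by powers of $\mathfrak m$, we obtain a filtration of $J$ with graded pieces $J_{i,e}$ and surjections
$$\operatorname{Sym}^e\Omega_{Z/A}\otimes G_i\twoheadrightarrow J_{i,e}\qquad(i+e<k).\tag{6.3}$$

These are generically isomorphisms. To see this, take a point $(x,a)\in Z^\circ$ at which all the $G_i$ are locally free. Choose $y_1,\dots,y_d\in\mathfrak m_x$ that restrict to coordinates on $Z_a$. The stalk $G_{a,x}$ is a free $\mathbb C\{y\}$-module, with a basis $(\epsilon_{il})$ in which the $\epsilon_{il}\in\mathcal I^iG_a$ lift a basis of $G_{i,a}$. Since $\mathfrak m_x=(y)+\mathcal I$ on this fibre,
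$$\mathfrak m_x^kG_{a,x}=\bigoplus_{i,l}(y)^{k-i}\epsilon_{il}.\tag{6.4}$$
Thus $J$ has rank $\sum_in_i\operatorname{rk}G_i$, where $n_i=\dim\mathbb C\{y\}/(y)^{k-i}$. This is also the sum of the ranks of the sources in (6.3).

So the kernels in (6.3) are torsion, and their determinants are effective. The sheaf $\Omega_{Z/A}$ is pulled back from $Z_B$ and is locally free on $Z'$. Therefore
$$c(J)\preceq\sum_in_i\,c(G_i)\preceq n_0\sum_ic(G_i),$$
where the second inequality uses (6.2) and $n_i\le n_0$.

Fix a Kähler form $\kappa_B$ on $B$, and consider the closed positive current
$$R=p_*(\omega^d\wedge g_J^*\kappa_J)+f^*\kappa_B.$$
By Steps 1 and 2, (6.2) and the last inequality,
$$\{R\}\le n_0\,d!\,\lambda_d(G)+(\text{an $f$-bounded class}).$$
By (K4), it remains to show that $R$ is smooth and strictly positive near some point.

**Step 5: strict positivity.** Let $Z''\subset Z'$ be the locus where all the $G_i$, and hence $J$, are locally free. Take a dense Zariski open subset of $A$ on which:

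* $W\to A$ is a submersion;
* $Z''\cap Z_a$ is dense in $Z_a$;
* the purity and injectivity hypotheses hold.

On this set $R$ is smooth. Suppose that it is nowhere strictly positive there. On an open set where its rank is constant, take an embedded real arc $a(s)$ tangent to its kernel. Then $f(a(s))=b$ is constant.

Choose an open set $O\subset Z_{B,b}$ meeting every irreducible component, and shorten the arc, so that $(x,a(s))\in Z''$ for all $x\in O$ and all $s$. The velocity $v$ of the arc $s\mapsto(x,a(s))$ lies in the kernel of $\omega$. So at this point, the integrand defining $R$ on $a'(s)$ is a positive multiple of
$$|dg_J(v)|^2_{\kappa_J}\ \omega^d|_{Z_{a(s)}}.$$
The integrand is nonnegative on the whole fibre and has integral zero. Hence $dg_J(v)=0$. In other words, for each $x\in O$ the quotient
$$E'_b\twoheadrightarrow G_{a(s)}/\mathfrak m_x^kG_{a(s)}$$
is independent of $s$.

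Let $N\subset G_{a(s)}$ be the image of $\ker(E_b'\to G_{a(s')})$. Local sections of $N$ lie in $\mathfrak m_x^kG_{a(s)}$ at every $x\in O$. If such a section lies in $\mathcal I^iG_{a(s)}$, then by (6.4) its image in the vector bundle $G_{i,a(s)}$ vanishes at every point of $O$. So it lies in $\mathcal I^{i+1}G_{a(s)}$ along $O$. By induction, $N$ vanishes along $O$.

Since $O$ meets every component of the support, $\dim N<d$. By purity, $N=0$. Exchanging $s$ and $s'$ shows that $G_{a(s)}$ and $G_{a(s')}$ are the same quotient of $E'_b$. This contradicts injectivity. ∎

### 6.3. Arbitrary quotients

**Proposition 6.4.** *Let $V\subset\operatorname{Quot}(E)$ be a compact irreducible analytic subset, and let $F$ be the universal quotient. There are a Kähler model $S\to V$, a proper analytic subset $\Sigma\subset S$ and a number $t_0$ with the following property. For every $t\ge t_0$, the class $\lambda_F(t)$ on $S$ contains a Kähler current that is smooth outside $\Sigma$.*

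The independence of $\Sigma$ from $t$ is needed in §7.

*Proof.* Start with any Kähler model $S$, of dimension $m$. Let $n$ bound the dimensions of the sheaves $F_s$. Let $F^j$ be the quotient of $F$ by its maximal subsheaf of dimension less than $m+j$. This gives
$$F=F^0\twoheadrightarrow F^1\twoheadrightarrow\dots\twoheadrightarrow F^{n+1}=0.$$
The kernel $G^j$ of $F^j\to F^{j+1}$ is zero or pure of dimension $m+j$.

Its general fibre is zero or pure of dimension $j$. Indeed, a sheaf of dimension $e$ is pure if and only if $\dim\{\operatorname{depth}\le l\}<l$ for all $l<e$ [ST]. Over the flat locus, restriction to a fibre lowers depth by $m$, and restriction to a general fibre lowers the dimensions of these sets by at least $m$.

By flattening, we may modify $S$ and take strict transforms so that all the $F^j$, and hence all the $G^j$, are flat. After a further modification, the irreducible components $Z^j_\alpha$ of $\operatorname{supp}G^j$ are families of $j$-folds. Let $m^j_\alpha>0$ be the multiplicity of $G^j$ along $Z_\alpha^j$.

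Consider the following maps from $S$ to products of Quot spaces:
$$\mathsf a_j(s)=(F^i_s,Z^i_{\alpha,s})_{i\ge j,\ \alpha},\qquad \mathsf b_j(s)=\big(\mathsf a_{j+1}(s),(Z^j_{\alpha,s})_\alpha\big).$$
Choose Kähler models $A_j$ and $B_j$ of their images, starting with the largest $j$, so that the natural maps
$$A_0\to B_0\to A_1\to B_1\to\dots\to B_n\to A_{n+1}=\text{point}$$
are holomorphic. The map $\mathsf a_0$ is generically injective, so after a last modification we may take $S=A_0$. Put $B_{-1}=S$. Fix Kähler classes $\kappa_j$ on $B_j$ for $-1\le j\le n$, and put $\kappa_{n+1}=0$.

The families $Z^j_\alpha$ are defined on $B_j$, and $F^j$ is defined on $A_j$. The surjection $F^j\to F^{j+1}$ is also defined on $A_j$, since it exists on all fibres and $F^{j+1}$ is flat.

Proposition 6.3 applies to $A_j\to B_j$, with $G=G^j$ and $E'=\ker(E\to F^{j+1})$. The spaces $Z^j_\alpha\times_{B_j}A_j$ are irreducible, as images of the irreducible families over $S$. Generic injectivity holds because $F^{j+1}_a$ and the quotient $G^j_a$ determine $F^j_a$. Since $\lambda_j(F^{j+1})$ comes from $B_j$, we conclude that for large $C$,
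$$\lambda_j(F^j)+C\kappa_j\ \text{ is big on }A_j.\tag{6.5}$$

By Lemma 5.2, $\lambda_j(G^i)=0$ for $i<j-1$, and
$$\lambda_j(F)=\lambda_j(F^j)+\sum_\alpha m_\alpha^{j-1}\lambda_j(\mathcal O_{Z_\alpha^{j-1}})\qquad(0\le j\le n+1).$$
The sum is empty for $j=0$, and $\lambda_j(F)=0$ for $j>n+1$.

The right side is defined on $B_{j-1}$. A big class dominates a Kähler class. So (6.5) and Lemma 6.2, applied to $B_{j-1}\to A_j$, show that $\lambda_j(F)+C\kappa_j$ is big on $B_{j-1}$. For small $\varepsilon>0$, all the classes
$$\xi_j=\lambda_j(F)+C\kappa_j-\varepsilon\kappa_{j-1}$$
are then big on the respective $B_{j-1}$.

By (K3), their pullbacks to $S$ contain positive currents that are smooth outside one proper analytic set $\Sigma$. Finally,
$$\lambda_F(t)=\varepsilon\kappa_{-1}+\sum_{j=0}^{n+1}t^j\xi_j+\sum_{j=0}^nt^j(\varepsilon t-C)\kappa_j .$$
The class $\kappa_{-1}$ is Kähler on $S$, and the other $\kappa_j$ are represented on $S$ by smooth semipositive forms. So $t_0=C/\varepsilon$ works. ∎

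## 7. Proofs of Theorems A and B

Let $Q_0\subset\operatorname{Quot}(E)$ be a compact analytic subset, and let $Q$ be a relatively compact open neighbourhood of it. The supports of the quotients parametrized by $Q$ lie in a compact set $X_0\subset X$, so §§4–6 apply. By Proposition 5.1, there are forms with potentials $\theta_j$ on $Q$ of class $\lambda_j(F)$. Put $\theta(t)=\sum t^j\theta_j$.

**Claim.** *Let $V\subset Q$ be a compact analytic subset. For every $t\gg0$ there is a smooth function $\psi$ on $Q$ such that $\theta(t)+dd^c\psi$, as a form on $Q$, is Kähler at every point of $V$.*

We use the gluing method of [DP, §3], and argue by induction on $\dim V$. The case $V=\emptyset$ is trivial.

Apply Proposition 6.4 to each irreducible component of $V$. Choose a nowhere dense analytic set $V'\subset V$ that contains the singular locus of $V$, the images of the sets $\Sigma$, and the loci over which the Kähler models are not isomorphisms. The set $V'$ does not depend on $t$.

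Fix $t$ large enough for Proposition 6.4 and for the induction hypothesis on $V'$. We obtain two functions.

* By induction, there is $\psi'$ such that $\theta(t)+dd^c\psi'$ is Kähler on a neighbourhood $O$ of $V'$ in $Q$.
* By Proposition 6.4 and the $\partial\bar\partial$-lemma, there is a smooth function $u$ on the manifold $V\setminus V'$, bounded above, with $\theta(t)+dd^cu>0$. On each model, add a small multiple of a function from (K3) with poles along the preimage of $V'$. We may then assume that $u\to-\infty$ along $V'$.

Choose an open set $O'$ with $V'\subset O'\Subset O$. Choose $c$ with $\psi'-c<u-1$ on $V\cap\partial O'$. Take a regularized maximum of $u$ and $\psi'-c$ on $V\cap O'$, and take $u$ on the rest of $V$. The resulting function equals $\psi'-c$ near $V'$. Extend it to a smooth function $\psi_0$ on $Q$ that equals $\psi'-c$ on a neighbourhood of $V'$ in $Q$. Then $\theta(t)+dd^c\psi_0$ is positive definite on $T_xV$ for all $x\in V$.

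It remains to obtain positivity on the larger spaces $T_xQ$. Let
$$\chi=\sum_a\chi_a|g_a|^2,$$
where each $g_a$ is a tuple of local generators of the ideal of $V$, and the $\chi_a\ge0$ are finitely many cutoff functions with $\sum\chi_a>0$ on $V$. At $x\in V$, the Levi form of $\chi$ on $T_xQ$ is semipositive with kernel $T_xV$. So $\theta(t)+dd^c(\psi_0+C\chi)$ is Kähler at $x$ for large $C$. The set of points of $V$ at which a given $C$ works is open and increases with $C$. By compactness, one $C$ works on all of $V$. This proves the Claim.

Taking $V=Q_0$ proves Theorem B.

If $X$ is compact, each connected component of $\operatorname{Quot}(E)$ is open, and it is compact by (K2). Take $Q=Q_0$ to be such a component. The Claim then gives a Kähler form on $Q$ of class $\lambda_F(t)$ for every $t\gg0$. This proves Theorem A. ∎

**Corollary 7.1.** *Let $X\to B$ be a flat surjective morphism of compact complex spaces. If $X$ is Kähler, then $B$ is Kähler.*

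For reduced $B$ this goes back to [V, BV]. Here $B$ may be non-reduced.

*Proof.* The fibres define a morphism $B\to D(X)$. It is a monomorphism by faithful flatness, and it is proper. Hence it is a closed embedding. ∎

**Corollary 7.2.** *Let $X\to B$ be a proper Kähler morphism, and let $D$ be a connected component of the relative Quot space of a coherent sheaf $E$. Every $b\in B$ has a neighbourhood over which $D$ is a Kähler space.*

*Proof.* After shrinking $B$, the space $X$ is Kähler. The relative Quot space is a closed subspace of $\operatorname{Quot}(E)\times B$, and $D\to B$ is proper by (K2). Apply Theorem B to the fibre $D_b$. ∎

## 8. Proof of Theorem C

Let $C$ be an elliptic curve, and give $L=C\times\mathbb C$ a flat Kähler metric. For each integer $n\ge1$, choose $n$ distinct points on $C\times\{n\}$. Let $\Lambda$ be the discrete set of all these points.

Choose disjoint small closed balls of radii $2r_x$ about the points $x\in\Lambda$. Choose a continuous function $r:L\to(0,\infty)$ that equals $r_x$ on the ball about $x$. Take two copies $N_1,N_2$ of
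$$\{(z,w)\in L\times\mathbb C^2:\ |w|<r(z)\}.$$
For $x\in\Lambda$ and $|z|,|w|<r_x$, identify $(x+z,w)\in N_1$ with $(x+w,z)\in N_2$.

The identification is a holomorphic isometry with closed graph. So the result is a connected flat Kähler fourfold $X$. The two zero sections give maps $\iota_1,\iota_2:L\to X$ that agree exactly on $\Lambda$.

Let $\sigma:\widetilde X\to X\times X$ be the blow-up of the diagonal, with exceptional divisor $\mathsf E$. It is a double cover of the space $X^{[2]}\subset D(X)$ of subspaces of length two.

Suppose that $X^{[2]}$ is Kähler. The pullback of a Kähler class to $\widetilde X$ has the form $\sigma^*\xi-e[\mathsf E]$, with $\xi\in H^2(X\times X,\mathbb R)$. Evaluating on a line in a fibre of $\mathsf E$ gives $e>0$.

The holomorphic curves
$$\gamma_n:C\to X\times X,\qquad y\mapsto(\iota_1(y,n),\iota_2(y,n))$$
are all homotopic, and $\gamma_n$ meets the diagonal at exactly $n$ points. So the degree of $\sigma^*\xi-e[\mathsf E]$ on the lift of $\gamma_n$ is at most $\xi\cdot\gamma_1-en$. This is negative for large $n$, which is impossible for the pullback of a Kähler class. ∎
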